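\documentclass[a4paper,12pt,reqno,oneside]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title[Irreducibility of Ap\'ery polynomials]{Irreducibility of Ap\'ery polynomials of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

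\begin{document}

\begin{abstract}
We prove that the Ap\'ery polynomials attached to $\zeta(2)$ and $\zeta(3)$ are irreducible in all sufficiently large degrees. This confirms conjectures of Z.-W.~Sun with at most finitely many exceptions. The result extends to a three-parameter family of binomial sums, whose differential equations have arbitrarily large order, and to any fixed number field. We show that the roots have bounded height, and then exclude factors of small degree by a variant of the Hasse principle for G-functions, in which Lucas congruences take the place of $p$-adic evaluation.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ap\'ery's proofs of the irrationality of $\zeta(3)$ and $\zeta(2)$ \cite{Ape79} are built on the values at $x=1$ of the \textbf{Ap\'ery polynomials}
\[ \sum_{k=0}^n \binom nk^2 \binom{n+k}k^2 x^k
   \qquad\text{and}\qquad
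   \sum_{k=0}^n \binom nk^2 \binom{n+k}k x^k. \]
They are expected to be irreducible over $\QQ$. A Newton polygon at a prime close to $n$ yields an irreducible factor of degree $n-o(n)$. The difficulty is to show that the complementary factor is trivial, however far $n$ may be from a prime.

We treat this problem for a larger family. Fix integers $a \geq 2$ and $b,c \geq 0$, and put
\[ F_n(x) = \sum_{k=0}^n \binom nk^a \binom{n+k}k^b \binom{2k}k^c x^k. \]
We prove the following.

\begin{theorem} \label{main}
Let $K$ be a number field. There exists $n_0 = n_0(a,b,c,K)$ such that the following statements hold for every $n \geq n_0$.
\begin{enumerate}[(i)]
\item If $a$ is even and $b+c \geq 1$, then $F_n$ is irreducible over $K$.
\item In all cases, $F_n = (1+4^cx)^i \, (1+2^{b+c}x)^j \, G_n$ for some integers $i,j \geq 0$ and some $G_n \in \QQ[x]$ which is irreducible over $K$.
\end{enumerate}
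\end{theorem}

Linear factors do occur in (ii): if $b=c=0$ and $n$ is odd, then $F_n(-1)=0$.

\subsection{Implications for Sun's conjectures}

Sun studied congruences for the first Ap\'ery polynomial in \cite{Sun12}, and for $g_n(x)=\sum_k \binom nk^2\binom{2k}k x^k$ in \cite{Sun16}. He conjectured that both Ap\'ery polynomials, as well as $g_n$, are irreducible over $\QQ$ for every $n \geq 1$ \cite{OEIS}.

\begin{corollary}
Each of these three conjectures holds for all but finitely many $n$.
\end{corollary}

\begin{proof}
Take $(a,b,c)=(2,2,0)$, $(2,1,0)$ and $(2,0,1)$ in Theorem~\ref{main}(i).
\end{proof}

We have not computed $n_0$, and we do not prove the conjectures for the finitely many remaining values of $n$.

\subsection{Heights and degrees of the roots}

Theorem~\ref{main} rests on two statements about individual roots. Let $h$ denote the absolute logarithmic Weil height.

\begin{theorem} \label{height-bound}
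There is a constant $C_1$, depending only on $a,b,c$, such that $h(\xi) \leq C_1$ for every $n \geq 1$ and every root $\xi$ of $F_n$.
\end{theorem}

Put $\lambda = (-1)^a4^c$. We call an algebraic number \textbf{exceptional} if it equals $1/\lambda$ or is a common root of $F_1$ and $F_3$. Since $F_1 = 1+2^{b+c}x$, there are at most two exceptional numbers.

\begin{theorem} \label{degree-bound}
There is a constant $C_2>0$, depending only on $a,b,c$, such that
\[ [\QQ(\xi):\QQ] \geq C_2 \, n \]
for every $n \geq 1$ and every root $\xi$ of $F_n$ which is not exceptional.
\end{theorem}

\subsection{The strategy}

Both bounds come from applying the product formula to an auxiliary polynomial.

\subsubsection{The height bound}
The equation $F_n(\xi)=0$ holds at every place, so it is a global relation in the sense of Bombieri \cite{Bom81}. His Hasse principle does not apply to it, because $F_n$ and its derivatives are linearly dependent over $\QQ(x)$. However, we show that this dependence is not detected by Pad\'e approximants whose degree is a small multiple of $n$. Such approximants are still good enough to bound $h(\xi)$.

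\subsubsection{The degree bound}
Let $p$ be a prime comparable with $n$, and write $n=jp+r$ with $0 \leq r<p$. Then $F_n \equiv F_j^p F_r \bmod p$. If a root $\xi$ of $F_n$ has small degree, then $F_j(\xi)$ is a unit above most of these primes, and so $p$ divides $F_r(\xi)$.

No single one of these divisibilities is contradictory, as $F_r(\xi)$ is usually much larger than $p$. To use them together, we construct a polynomial $P$ whose value at each $r$ in a long interval is a multiple of $F_r(\xi)$. All the primes in question then divide the one number $P(n)$. The degree of $P$ is smaller than the length of the interval by a constant factor, and this makes $P(n)$ too small to have so many prime factors. The main work is to arrange that $P(n) \neq 0$, uniformly in $\xi$. For this we use the recurrence satisfied by the $F_r$.

\subsection{Literature review}

The prototype for these questions is Stieltjes' conjecture on the irreducibility of the Legendre polynomials, which are the case $(a,b,c)=(2,0,0)$ after a change of variable. Holt \cite{Hol12} and Wahab \cite{Wah52} treated many degrees near primes by local arguments; see \cite{CH14} for an account. Proposition~\ref{large-factor} below is an argument of this kind. The Legendre case is governed by an equation of order two, and we make no claim of priority for it. Our concern is with equations of order at least three. For the Ap\'ery polynomials, Eisenstein's criterion settles some sparse sets of degrees, for instance the $\zeta(2)$ polynomial when $n+1$ is prime. We know of no earlier result covering all large degrees.

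The Hasse principle for G-functions is due to Bombieri \cite{Bom81} and was developed by Andr\'e \cite{And89}. Bounded height for the roots of certain sequences of polynomials of growing degree was proved, by means of Pad\'e approximation and Siegel's lemma, by Beukers \cite{Beu97} and by Amoroso, Masser and Zannier \cite{AMZ17}. Our use of approximants of the second kind, which keeps the denominators of derivatives under control, follows the Chudnovskys \cite{CC85}. Auxiliary constructions were combined with congruences modulo many primes by Perelli and Zannier \cite{PZ84}. The degree estimate in Lemma~\ref{difference-zero} is an arithmetic form of one used by Petkov\v sek \cite{Pet92}, and the proof of Lemma~\ref{density-zero} uses an argument of B\'ezivin \cite{Bez89} and Methfessel \cite{Met00}.

\subsection{Structure of the paper}

Section~\ref{sec:prelims} collects facts about heights, congruences and exceptional numbers. In Section~\ref{sec:systems}, we write down the differential and difference systems attached to $F_n$, and prove a non-degeneracy statement for each. Theorem~\ref{height-bound} is proved in Section~\ref{sec:height}. Section~\ref{sec:hasse} contains the Hasse principle for the recurrence. We deduce Theorems~\ref{degree-bound} and~\ref{main} in Section~\ref{sec:proofs}.

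\section{Preliminaries} \label{sec:prelims}

\subsection{Notation}

We put $s=b+c$, $\mu=a+b+c$ and $\theta = x\,d/dx$. Constants, including implied constants, depend only on $a,b,c$ unless we say otherwise. For $0 \leq i<\mu$, the polynomial $\theta^iF_n$ has degree at most $n$ and non-negative integer coefficients whose sum is at most $e^{O(n)}$.

The degree of a vector of polynomials is the largest degree of its entries. Such a vector is \textbf{primitive} if its entries have no common zero.

\subsection{Heights and Siegel's lemma}

For a place $v$ of a number field $K$, let $\abs{\cdot}_v$ extend the usual absolute value on $\QQ_v$, and put $n_v=[K_v:\QQ_v]/[K:\QQ]$. The weights $n_v$ of the places above a given place of $\QQ$ add up to $1$. For $\alpha \in K^\times$, we have
\[ \sum_v n_v \log\abs{\alpha}_v = 0, \qquad h(\alpha) = \sum_v n_v \log\max(1,\abs{\alpha}_v) = h(1/\alpha). \]
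For a non-zero vector $Q$, let $\abs{Q}_v$ be the largest absolute value of an entry, and put $h(Q)=\sum_v n_v\log\abs{Q}_v$. We use the standard properties of heights \cite[Ch.~1]{BG06}. In particular, the roots of a non-zero polynomial of bounded degree, whose coefficients have bounded height, have bounded height.

\begin{lemma} \label{few-primes}
Let $K$ be a number field of degree $d$ and let $\alpha \in K^\times$. The primes $p$ lying below a place with $\abs{\alpha}_v>1$ satisfy $\sum \log p \leq d\,h(\alpha)$. The same holds for the primes lying below a place with $\abs{\alpha}_v<1$.
\end{lemma}

\begin{proof}
If $v \mid p$ has ramification index $e$ and $\abs{\alpha}_v>1$, then $n_v \geq e/d$ and $\log\abs{\alpha}_v \geq (\log p)/e$. For the second statement, replace $\alpha$ by $1/\alpha$.
\end{proof}

The classical Siegel's lemma \cite[Lemma~2.9.1]{BG06} says that a system of $m$ homogeneous linear equations in $T>m$ unknowns, with integer coefficients of absolute value at most $X \geq 1$, has a non-zero integer solution with entries of absolute value at most $(TX)^{m/(T-m)}$. We also need a version over $\Qbar$.

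\begin{lemma} \label{siegel}
Let $W \subset \Qbar^R$ be a subspace of dimension $m \geq 1$, defined by linear equations whose coefficient vectors have height at most $H \geq 0$. Then $W$ contains a non-zero vector $Q$ with
\[ h(Q) \leq \frac Rm (H+\log R) + R. \]
\end{lemma}

\begin{proof}
Let $h_2(W)$ be the height of the Pl\"ucker vector of $W$, formed with Euclidean norms at the archimedean places. By duality and Hadamard's inequality, $h_2(W) \leq (R-m)(H+\frac12\log R)$. The absolute Siegel's lemma of Roy and Thunder \cite{RT96} gives a basis $Q_1,\dotsc,Q_m$ of $W$ with $\sum_i h(Q_i) \leq h_2(W)+m^2$. Take a basis vector of least height.
\end{proof}

\subsection{Lucas congruences}

The next lemma is the polynomial form of congruences of Gessel \cite{Ges82} and McIntosh \cite{McI92}.

\begin{lemma} \label{lucas}
Let $p$ be a prime, and let $n=jp+r$ with $j \geq 0$ and $0 \leq r<p$. Then
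\[ F_n(x) \equiv F_j(x^p)F_r(x) \equiv F_j(x)^pF_r(x) \pmod{p\ZZ[x]}. \]
\end{lemma}

\begin{proof}
Write $k=ip+l$ with $0 \leq l<p$. By Lucas' theorem, modulo $p$ we have
\[ \binom nk \equiv \binom ji\binom rl, \quad
   \binom{n+k}k \equiv \binom{j+i}i\binom{r+l}l, \quad
   \binom{2k}k \equiv \binom{2i}i\binom{2l}l. \]
(Both sides of the second congruence vanish when $r+l \geq p$, and both sides of the third vanish when $2l \geq p$.) Multiply, and sum over $i$ and $l$.
\end{proof}

\subsection{Exceptional numbers}

\begin{lemma} \label{exceptional}
\leavevmode
\begin{enumerate}[(i)]
\item The polynomials $F_1$ and $F_2$ have no common root.
\item An exceptional root of $F_n$ equals $-4^{-c}$ or $-2^{-s}$.
\item If $a$ is even and $s \geq 1$, then no $F_n$ has an exceptional root.
\end{enumerate}
\end{lemma}

\begin{proof}
The root of $F_1$ is $-2^{-s}$, and
\begin{align*}
   2^sF_2(-2^{-s}) &= 2^s-2^{a+c}3^b+3^s,
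\\ 2^sF_3(-2^{-s}) &= 3^a(5^b3^c-4^b2^c)-(5^s-2^s).
\end{align*}
The first number is odd if $s \geq 1$, and equals $2-2^a$ if $s=0$. This gives (i). Part (ii) holds because $F_n$ has no positive root.

In (iii) we have $1/\lambda>0$, so we need only show that $F_3(-2^{-s}) \neq 0$. Suppose otherwise. Then $3^a$ divides $5^s-2^s$, whose $3$-adic valuation is $1+\ord_3(s)$. Hence $3^{a-1}$ divides $s$. We also have
\[ 5^b(3^{a+c}-5^c) = 2^s(3^a2^b-1). \]
Thus $5^b$ divides $3^a2^b-1$, and $5^c<3^{a+c}$. These imply $b<1.2a$ and $c<2.2a$. Therefore $3^{a-1} \leq s<3.4a$, and since $a$ is even we get $a=2$. Now $b \leq 2$ and $5^b$ divides $9\cdot2^b-1$, so $b=0$. Then $c=s=3$, and the second number above equals $171-117 \neq 0$.
\end{proof}

For $\xi \in \Qbar$, put $Z(\xi)=\{ r \geq 0 : F_r(\xi)=0 \}$.

\begin{lemma} \label{no-progression}
For every $\xi \in \Qbar$, infinitely many $r \geq 0$ lie outside $Z(\xi)$. If $\xi$ is not exceptional, then $Z(\xi)$ contains no infinite arithmetic progression.
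\end{lemma}

\begin{proof}
Let $S=\{1,2,3\} \setminus Z(\xi)$. This set is non-empty by Lemma~\ref{exceptional}(i). Given $q \geq 1$, choose a prime $p>3$ with $p \equiv 1 \bmod q$ such that, above $p$, the number $\xi$ is integral and $F_j(\xi)$ is a unit for each $j \in S$. By Lemma~\ref{lucas}, an integer whose base $p$ digits all lie in $S$ is not in $Z(\xi)$. This proves the first statement.

If $\xi$ is not exceptional, then $S$ contains $1$ or contains both $2$ and $3$. An integer is congruent modulo $q$ to the sum of its base $p$ digits. So every residue class modulo $q$ contains arbitrarily large integers with all their digits in $S$.
\end{proof}

\section{Differential and difference systems} \label{sec:systems}

\subsection{The hypergeometric system}

For an indeterminate $N$, define
\[ F_N = \sum_{k \geq 0} \binom Nk^a\binom{N+k}k^b\binom{2k}k^c x^k \in \QQ[N][\![x]\!]. \]
It specialises to $F_n$ at each integer $N=n \geq 0$. Put
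\[ \Pi(X) = (X-N)^a(X+N+1)^b(X+\tfrac12)^c = X^\mu + \sum_{i<\mu}\pi_i(N)X^i. \]
The ratio of the coefficients of $x^{k+1}$ and $x^k$ in $F_N$ is $\lambda\Pi(k)/(k+1)^\mu$. Hence
\begin{equation} \label{eqn:hypergeometric}
\bigl(\theta^\mu-\lambda x\,\Pi(\theta)\bigr)F_N=0.
\end{equation}
Let $\bF_N$ be the column vector with entries $F_N,\theta F_N,\dotsc,\theta^{\mu-1}F_N$. Then \eqref{eqn:hypergeometric} says that $\nabla_N\bF_N=0$, where
\[ \nabla_N=\theta-M, \qquad M = M_0+\frac{\lambda x}{1-\lambda x}M_1. \]
Here $M_0$ has ones on the superdiagonal and zeros elsewhere, while the last row of $M_1$ is $(\pi_0,\dotsc,\pi_{\mu-1})$ and its other rows vanish. Note that $M_0-M_1$ is the companion matrix of $\Pi$. We write $\nabla_\nu$ for the specialisation at $N=\nu$.

\begin{lemma} \label{irreducible}
\leavevmode
\begin{enumerate}[(i)]
\item If $\nu \in \CC\setminus\ZZ$, then the only $\CC(x)$-subspaces of $\CC(x)^\mu$ stable under $\nabla_\nu$ are $0$ and $\CC(x)^\mu$.
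\item The entries of $\bF_N$ are linearly independent over $\QQ(N,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $\lambda x$, equation \eqref{eqn:hypergeometric} is hypergeometric. Its upper parameters are among $-\nu$, $\nu+1$ and $\frac12$, and its lower parameters all equal $1$. A hypergeometric equation has irreducible monodromy if no upper parameter differs from a lower one by an integer \cite[Props.~3.2 and~3.3]{BH89}. The local solutions lying in a stable subspace of dimension $\rho$ form a monodromy invariant space of dimension $\rho$. This proves (i).

The row vectors $\beta$ over $\QQ(N,x)$ with $\beta\bF_N=0$ form a proper subspace, stable under $\beta \mapsto \theta\beta+\beta M$. Its annihilator is non-zero and stable under $\nabla_N$. Substituting a transcendental number for $N$ and using (i), we obtain (ii).
\end{proof}

\subsection{The difference system}

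Let $\cR=\QQ[N,x,(N+1)^{-1},(1-\lambda x)^{-1}]$. It will matter that the only denominator involving $N$ is $N+1$.

\begin{lemma} \label{contiguity}
There is a matrix $B \in \GL_\mu(\cR)$ such that $\bF_N=B\,\bF_{N+1}$.
\end{lemma}

\begin{proof}
For $G \in \QQ(N)[\![x]\!]$, let $\langle G \rangle$ be the $\cR$-module spanned by $G,\theta G,\theta^2G,\dotsc$. By \eqref{eqn:hypergeometric} and Lemma~\ref{irreducible}(ii), the entries of $\bF_N$ form a basis of $\langle F_N \rangle$, and likewise for $N+1$. So it is enough to show that $\langle F_N \rangle=\langle F_{N+1} \rangle$.

Suppose that $G$ is killed by $\theta^\mu-\lambda x(\theta+\alpha)\Pi_1(\theta)$, where $\alpha=\pm(N+1)$ and $\Pi_1 \in \QQ[N][X]$. Writing $X^\mu=(X+\alpha)S(X)+(-\alpha)^\mu$, we get
\[ (-\alpha)^\mu G = \bigl(\lambda x\,\Pi_1(\theta)-S(\theta)\bigr)(\theta+\alpha)G. \]
Thus $\langle G \rangle=\langle(\theta+\alpha)G\rangle$. Moreover, $(\theta+\alpha)G$ is killed by $\theta^\mu-\lambda x(\theta+\alpha+1)\Pi_1(\theta)$. We may therefore apply this step $b$ times to $F_N$ with $\alpha=N+1$, and $a$ times to $F_{N+1}$ with $\alpha=-N-1$. This gives
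\[ \langle F_N \rangle=\langle(N+1+\theta)^bF_N\rangle, \qquad
   \langle F_{N+1} \rangle=\langle(N+1-\theta)^aF_{N+1}\rangle. \]
Finally, a comparison of coefficients shows that
\[ (N+1)^a(N+1+\theta)^bF_N=(N+1)^b(N+1-\theta)^aF_{N+1}. \qedhere \]
\end{proof}

Fix an integer $\kappa \geq 1$ such that $(N+1)^\kappa B$ and $(N+1)^\kappa B^{-1}$ are polynomial in $N$, of degree at most $2\kappa$.

\subsection{Stable subspaces for the differential system}

Let $n$ be a positive integer. For $w \in \QQ[x]^\mu$ and $k \geq 0$, put
\[ w^{[k]} = \frac{(1-\lambda x)^k}{k!}\,\nabla_n(\nabla_n-1)\dotsm(\nabla_n-k+1)\,w. \]
By induction on $k$, this is a polynomial vector of degree at most $\deg w+k$.

The operator $\nabla_n$ does have proper stable subspaces, such as the line spanned by $\bF_n$. The next lemma says that they contain no non-zero polynomial vector of small degree.

\begin{lemma} \label{differential-zero}
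If $n$ is sufficiently large and $w \in \QQ[x]^\mu$ is non-zero of degree at most $n/(4\mu)$, then $w^{[0]},\dotsc,w^{[\mu-1]}$ are linearly independent over $\QQ(x)$.
\end{lemma}

\begin{proof}
Suppose not. Then, for some $\rho$ with $1 \leq \rho<\mu$, the vectors $w^{[0]},\dotsc,w^{[\rho-1]}$ form a basis of a $\nabla_n$-stable subspace $\cN$. Let $\omega$ be a primitive polynomial vector spanning $\bigwedge^\rho\cN$, and let $m=\deg\omega$. Then $0 \leq m \leq n/4+\mu^2$.

Let $\nabla_n$, $M_0$ and $M_1$ act on the exterior power by the Leibniz rule. The polynomial vector $(1-\lambda x)\nabla_n\omega$ is proportional to $\omega$ and has degree at most $m+1$. Since $\omega$ is primitive, there are constants $g_0,g_1$ such that
\begin{equation} \label{eqn:omega}
\nabla_n\omega=\Bigl(g_0+\frac{g_1\lambda x}{1-\lambda x}\Bigr)\omega.
\end{equation}
Examining \eqref{eqn:omega} at $x=0$, $x=1/\lambda$ and $x=\infty$, we find that $-g_0$, $-g_1$ and $m-g_0+g_1$ are eigenvalues on the exterior power of $M_0$, $M_1$ and $M_0-M_1$ respectively. Consequently:
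\begin{enumerate}
\item $g_0=0$;
\item $g_1=-\epsilon\,\pi_{\mu-1}(n)$ with $\epsilon \in \{0,1\}$, where $\pi_{\mu-1}(n)=(b-a)n+b+c/2$;
\item $m+g_1$ is a sum of $\rho$ numbers, each equal to $n$, $-n-1$ or $-\frac12$.
\end{enumerate}
So $m=en+O(1)$ for some integer $e$. For large $n$, the bounds on $m$ force $e=0$. Thus $m \leq m_0$ for a constant $m_0$.

Now fix $\rho$ and $\epsilon$. Consider the set of $\nu \in \CC$ for which there is a non-zero $\omega \in \bigwedge^\rho\CC[x]^\mu$ of degree at most $m_0$ satisfying the Pl\"ucker relations, as well as \eqref{eqn:omega} with $\nu$ in place of $n$, $g_0=0$ and $g_1=-\epsilon\,\pi_{\mu-1}(\nu)$. These conditions are polynomial in $\nu$ and homogeneous in the coefficients of $\omega$, so the set is Zariski closed. Such an $\omega$ defines a $\nabla_\nu$-stable subspace of dimension $\rho$. By Lemma~\ref{irreducible}(i), the set is contained in $\ZZ$. It is therefore finite, and does not contain $n$ when $n$ is large.
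\end{proof}

\subsection{Stable subspaces for the difference system} \label{subsec:difference}

Let $\xi \neq 1/\lambda$ be algebraic. Write $B(N)$ for the specialisation of $B$ at $x=\xi$, and put $u_r=\bF_r(\xi) \in \Qbar^\mu$. For every integer $r \geq 0$, the matrix $B(r)$ is invertible and
\[ u_r=B(r)u_{r+1}. \]
The first entry of $u_r$ is $F_r(\xi)$. Since $F_0=1$, no $u_r$ vanishes.

Define a semilinear operator $\sigma$ on $\Qbar(N)^\mu$ by $(\sigma w)(N)=B(N)w(N+1)$. For a $\Qbar(N)$-subspace $\cN$ and an integer $r \geq 0$, let $\cN(r) \subset \Qbar^\mu$ consist of the values at $r$ of those vectors in $\cN$ which are regular at $r$. It has the same dimension as $\cN$. If $\cN$ is stable under $\sigma$, then
\begin{equation} \label{eqn:fibres}
B(r)\,\cN(r+1)=\cN(r) \qquad (r \geq 0).
\end{equation}

\begin{lemma} \label{difference-zero}
For every $H \geq 0$, there exists $n_1(H)$ with the following property. Suppose that $h(\xi) \leq H$, that $\cN$ is stable under $\sigma$, and that $u_r \in \cN(r)$ for some $r \geq 0$. Then, for every $n \geq n_1(H)$, the space $\cN(n)$ contains a vector whose first entry is non-zero.
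\end{lemma}

\begin{proof}
By \eqref{eqn:fibres}, we have $u_r \in \cN(r)$ for all $r \geq 0$. Let $\rho=\dim\cN \geq 1$. There is nothing to prove if $\rho=\mu$, so assume that $\rho<\mu$. In this proof, ``bounded'' means bounded in terms of $a,b,c$ and $H$.

\emph{Step 1: $\cN$ has bounded degree.}
Let $\omega$ be a primitive polynomial vector spanning $\bigwedge^\rho\cN$. The vectors $\omega(N+1)$ and $(\bigwedge^\rho B(N))^{-1}\omega(N)$ are proportional. Both $\omega(N)$ and $\omega(N+1)$ are primitive, and $(N+1)^\kappa B^{\pm1}$ are polynomial. Hence
\[ \omega(N+1)=z\,\Gamma(N)\,\omega(N), \qquad \Gamma(N)=(N+1)^e\bigl(\textstyle\bigwedge^\rho B(N)\bigr)^{-1}, \]
for some $z \in \Qbar^\times$ and some integer $e$ with $\abs{e} \leq \kappa\mu$.

Let $y$ be a non-zero entry of $\omega$, and let $t=\binom\mu\rho$. For $0 \leq i \leq t$, we have $y(N+i)=z^i\ell_i(N)\omega(N)$, where $\ell_i$ is a row of $\Gamma(N+i-1)\dotsm\Gamma(N)$. These $t+1$ rows of length $t$ are linearly dependent. By Cramer's rule, there are polynomials $P_i$, not all zero, of bounded degree and with coefficients of bounded height, such that
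\begin{equation} \label{eqn:scalar}
\sum_{i=0}^t P_i(N)\,z^{-i}\,y(N+i)=0.
\end{equation}
The terms of highest degree in $N$ give a non-trivial polynomial equation for $z^{-1}$, so $h(z)$ is bounded.

Let $\Delta$ be the forward difference operator. We can rewrite \eqref{eqn:scalar} as $\sum_{i=0}^t S_i\,\Delta^iy=0$, where the polynomials $S_i$ are again not all zero, of bounded degree and with coefficients of bounded height. Let $I$ be the set of $i$ for which $\deg S_i-i$ is maximal, and let $s_i$ be the leading coefficient of $S_i$. The terms of highest degree now show that $\deg y$ is a root of the non-zero polynomial
\[ \sum_{i \in I} s_i\,X(X-1)\dotsm(X-i+1). \]
So $\deg y$ is a rational integer of bounded height. Therefore $\deg\omega \leq m_1$, for some $m_1$ depending only on $a,b,c,H$.

\emph{Step 2: $\xi$ lies in a finite set.}
The space $\cN$ is defined by the equation $w\wedge\omega=0$. As $\rho<\mu$, some coordinate of this equation gives a non-zero polynomial row vector $\beta(N)$, of degree at most $m_1$, which annihilates $\cN$. Then $\beta(r)u_r=0$ for all $r \geq 0$.

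Consider the matrix with entries $r^j\theta^iF_r(x)$, whose rows are indexed by $r \geq 0$ and whose columns are indexed by $0 \leq i<\mu$ and $0 \leq j \leq m_1$. We have just seen that its columns become linearly dependent at $x=\xi$. On the other hand, they are independent over $\QQ(x)$. Indeed, a dependence would give a non-zero row vector $\beta'$ over $\QQ[N,x]$ such that every coefficient of $\beta'\bF_N \in \QQ[N][\![x]\!]$ vanishes at $N=0,1,2,\dotsc$, contrary to Lemma~\ref{irreducible}(ii). So $\xi$ is a root of a fixed non-zero maximal minor.

\emph{Step 3: conclusion.}
By Step 2, we may allow $n_1$ to depend on $\xi$. Let $\mathcal{B}$ be the space of row vectors $\beta$ over $\Qbar(N)$ such that $\beta(r)u_r=0$ for all large $r$. By Lemma~\ref{no-progression}, it does not contain $(1,0,\dotsc,0)$. So there is a polynomial vector $w_\xi$, depending only on $\xi$, which is annihilated by $\mathcal{B}$ and has non-zero first entry. The annihilator of $\cN$ is contained in $\mathcal{B}$, so $w_\xi \in \cN$. For large $n$, the vector $w_\xi(n)$ has the required property.
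\end{proof}

\section{Proof of the height bound} \label{sec:height}

In this section we prove Theorem~\ref{height-bound}. Let $\xi$ be a root of $F_n$. Then $\xi \neq 0$, and we may assume that $\xi \neq 1/\lambda$ and that $n$ is large. Put
\[ T=\Bigl\lfloor \frac n{4\mu} \Bigr\rfloor, \qquad
   L=\Bigl\lceil \Bigl(1-\frac1\mu+\frac1{4\mu^2}\Bigr)T \Bigr\rceil. \]

\subsection{Construction of the approximants}

We look for $Q \in \ZZ[x]$ of degree less than $T$ such that the coefficients of $x^L,\dotsc,x^{T-1}$ in $Q\bF_n$ vanish. This is a system of $\mu(T-L) \leq (1-\frac1{4\mu})T$ equations in $T$ unknowns. By Siegel's lemma, it has a non-zero solution with coefficients of size $e^{O(n)}$.

Let $w$ be the polynomial vector of degree less than $L$ such that $w \equiv Q\bF_n \bmod x^T$. Since $F_n(0)=1$, we have $w \neq 0$. The operator $\nabla_n$ preserves $x^T\QQ[\![x]\!]^\mu$, and $\nabla_n(Q\bF_n)=(\theta Q)\bF_n$. Therefore
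\begin{equation} \label{eqn:pade}
w^{[k]} \equiv Q_k\bF_n \bmod x^T, \quad\text{where}\quad Q_k=(1-\lambda x)^k\,\frac{x^k}{k!}\frac{d^kQ}{dx^k} \in \ZZ[x].
\end{equation}
If $L+k \leq T$, then $w^{[k]}$ has degree less than $T$, so it is a truncation of $Q_k\bF_n$. In this range, both $Q_k$ and $w^{[k]}$ have integer coefficients of size $e^{O(n)}$.

\subsection{Non-vanishing}

By Lemma~\ref{differential-zero}, the polynomial $\det(w^{[0]},\dotsc,w^{[\mu-1]})$ is non-zero. Its degree is at most $\mu L+\mu^2$, and by \eqref{eqn:pade} it is divisible by $x^{(\mu-1)T}$. Hence its order of vanishing $m$ at $\xi$ satisfies
\[ m \leq \mu L+\mu^2-(\mu-1)T \leq \frac T{4\mu}+O(1). \]

Embed $\QQ(\xi)$ in $\CC$. Let $Y$ be a fundamental matrix of solutions of $\nabla_n$ near the ordinary point $\xi$, and put $f=Y^{-1}w$. Then
\[ w^{[k]}=\frac{x^k(1-\lambda x)^k}{k!}\,Y\,\frac{d^kf}{dx^k}. \]
So the Wronskian of the entries of $f$ vanishes to order exactly $m$ at $\xi$. Differentiating it $m$ times, we see that the derivatives of $f$ at $\xi$ of order less than $m+\mu$ span $\CC^\mu$. The same then holds for the vectors $w^{[k]}(\xi)$ with $k<m+\mu$.

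Choose such a $k$ for which the first entry $P$ of $w^{[k]}$ has $P(\xi) \neq 0$. As $\mu \geq 2$ and $n$ is large,
\[ \deg P \leq L+k \leq \Bigl(1-\frac1{2\mu}\Bigr)T. \]

\subsection{The product formula}

By \eqref{eqn:pade}, we have $P-Q_kF_n=x^TS$, where $S \in \ZZ[x]$ has degree $O(n)$ and coefficients of size $e^{O(n)}$. Since $F_n(\xi)=0$, this gives $P(\xi)=\xi^TS(\xi)$.

We use this expression at the places with $\abs{\xi}_v \leq 1$, and we estimate $P(\xi)$ directly at the other places. Putting $\epsilon_v=1$ for archimedean $v$ and $\epsilon_v=0$ otherwise, we get
\[ \log\abs{P(\xi)}_v \leq O(\epsilon_vn)+
\begin{cases}
   T\log\abs{\xi}_v & \text{if } \abs{\xi}_v \leq 1,
\\ (\deg P)\log\abs{\xi}_v & \text{if } \abs{\xi}_v>1.
\end{cases} \]
The product formula yields $(T-\deg P)\,h(\xi) \leq O(n)$. Since $T-\deg P \geq T/(2\mu)$, we conclude that $h(\xi)=O(1)$. This proves Theorem~\ref{height-bound}. \qed

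\section{A Hasse principle for the recurrence} \label{sec:hasse}

\subsection{Statement}

Put $\gamma=1-\frac1{4\mu}$. The following theorem limits the number of primes $p$ which can divide $F_r(\xi)$, where $r$ is the remainder of $n$ modulo $p$. It does not assume that $\xi$ is a root of $F_n$, and it does not involve the degree of $\xi$.

\begin{theorem} \label{hasse}
There are constants $C_3,R_0>0$ with the following property. Let $\xi \neq 1/\lambda$ be algebraic with $h(\xi) \leq C_1$, and let $n \geq R \geq R_0$ be integers. Let $\cP$ be a set of primes such that, for each $p \in \cP$:
\begin{enumerate}[(i)]
\item $p>R$;
\item the remainder $r_p$ of $n$ modulo $p$ is less than $\gamma R$;
\item $\abs{\xi}_v \leq 1$ and $\abs{F_{r_p}(\xi)}_v \leq \abs{p}_v$ at every place $v$ of $\QQ(\xi)$ above $p$.
\end{enumerate}
Then
\[ \sum_{p \in \cP}\log p \leq \Bigl(1-\frac3{4\mu}\Bigr)R\log\frac nR+C_3R. \]
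\end{theorem}

The proof occupies the rest of this section. We keep the notation of Section~\ref{subsec:difference}, and we take $R$ large. In particular, we require $R_0 \geq n_1(C_1)$.

\subsection{Construction of the interpolating vector}

Let $\Lambda$ be the set of $w \in \Qbar[N]^\mu$ such that $w(r) \in \Qbar u_r$ for $0 \leq r<R$. Let $\Lambda_L$ be the $\Qbar$-subspace of vectors of degree less than $L$. Then
\[ \dim\Lambda_L \geq \mu L-(\mu-1)R, \qquad \dim\Lambda_{L+1} \leq \dim\Lambda_L+\mu. \]
Put $\eta=1/(16\kappa\mu)$, and let $L$ be the least integer with $\dim\Lambda_L \geq \eta R$. The two inequalities give
\begin{equation} \label{eqn:L}
L \leq \Bigl(1-\frac1\mu+\eta\Bigr)R+1 < R, \qquad \dim\Lambda_L \leq \eta R+\mu.
\end{equation}

For $w \in \Lambda_L$, write $w(r)=Q_ru_r$. The map $w \mapsto Q=(Q_0,\dotsc,Q_{R-1})$ identifies $\Lambda_L$ with the subspace of $\Qbar^R$ defined by
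\[ \sum_{i=0}^L(-1)^i\binom Li Q_{r+i}\,u_{r+i}=0 \qquad (0 \leq r<R-L). \]
The coefficients of these equations are values at $\xi$ of integer polynomials of degree less than $R$, with coefficients of size $e^{O(R)}$. Since $h(\xi) \leq C_1$, each equation has height $O(R)$. By Lemma~\ref{siegel}, we can fix a non-zero $w \in \Lambda_L$ with
\begin{equation} \label{eqn:hQ}
h(Q)=O(R).
\end{equation}

For $k \geq 0$, define
\[ w_k(N)=\binom{N+k}k^{\kappa}(\sigma^kw)(N)=\binom{N+k}k^{\kappa}B(N)\dotsm B(N+k-1)\,w(N+k). \]
The binomial coefficient clears the denominators, so $w_k$ is a polynomial vector of degree less than $L+2\kappa k$. Furthermore,
\begin{equation} \label{eqn:values}
w_k(r)=\binom{r+k}k^{\kappa}Q_{r+k}\,u_r \qquad (0 \leq r<R-k).
\end{equation}

\subsection{Non-vanishing}

\begin{lemma} \label{nonvanishing}
For some $k \leq \eta R+O(1)$, the first entry of $w_k(n)$ is non-zero.
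\end{lemma}

\begin{proof}
Let $\cN$ be the $\Qbar(N)$-span of all the $w_k$, and let $\rho=\dim\cN$. Then $\cN$ is stable under $\sigma$ and has basis $w_0,\dotsc,w_{\rho-1}$. Some $Q_r$ is non-zero, and for this $r$ we have $u_r \in \cN(r)$. By Lemma~\ref{difference-zero}, $\cN(n)$ contains a vector with non-zero first entry. So it suffices to show that the $w_k(n)$ with $k \leq \eta R+O(1)$ span $\cN(n)$.

Call an integer $\nu \geq R$ \emph{degenerate} if there is a non-trivial relation $\sum_{k<\rho}\alpha_{\nu k}w_k(\nu)=0$. Put $\chi(N)=\prod_{i=1}^\mu(N-R+i)$. For each degenerate $\nu$, the vector
\[ \frac{\chi(N)}{N-\nu}\sum_{k<\rho}\alpha_{\nu k}\,w_k(N) \]
is polynomial, and by \eqref{eqn:values} it lies in $\Lambda_{L+2\kappa\mu+\mu}$. As $\nu$ varies, these vectors are linearly independent over $\Qbar$. This is because $w_0,\dotsc,w_{\rho-1}$ are independent over $\Qbar(N)$ and the functions $1/(N-\nu)$ are independent over $\Qbar$. By \eqref{eqn:L}, there are therefore at most $\eta R+O(1)$ degenerate integers.

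Choose $t$ with $0 \leq t \leq \eta R+O(1)$ such that $n+t$ is not degenerate. The vectors $w_k(n+t)$ with $k<\rho$ form a basis of $\cN(n+t)$. Now $w_{t+k}(n)$ is a non-zero multiple of $B(n)\dotsm B(n+t-1)\,w_k(n+t)$. By \eqref{eqn:fibres}, the vectors $w_t(n),\dotsc,w_{t+\rho-1}(n)$ form a basis of $\cN(n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{hasse}}

Take $k$ as in Lemma~\ref{nonvanishing}, and let $P$ be the first entry of $w_k$. Thus $P(n) \neq 0$. Put $D=\lfloor(1-\frac3{4\mu})R\rfloor$. By \eqref{eqn:L} and the choice of $\eta$, for large $R$ we have
\[ \deg P<L+2\kappa k \leq \Bigl(1-\frac{13}{16\mu}\Bigr)R+O(1) \leq D, \qquad R-k \geq \gamma R. \]
Hence \eqref{eqn:values} gives
\begin{equation} \label{eqn:P-values}
P(r)=\binom{r+k}k^{\kappa}Q_{r+k}\,F_r(\xi) \qquad (0 \leq r<\gamma R),
\end{equation}
and Newton's interpolation formula gives
\begin{equation} \label{eqn:newton}
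P(N)=\sum_{i<D}\beta_i\binom Ni, \qquad \beta_i=\sum_{r=0}^i(-1)^{i-r}\binom ir P(r).
\end{equation}
We estimate $P(n)$ at each place $v$ of a number field containing $\xi$ and the $Q_r$. Put $X_v=\abs{Q}_v\max(1,\abs{\xi}_v)^R$.

If $v$ is non-archimedean, then \eqref{eqn:P-values} shows that $\abs{\beta_i}_v \leq X_v$. So $\abs{P(n)}_v \leq X_v$.

Suppose in addition that $v$ lies above some $p \in \cP$. As $p>R>D$, we have $\binom ni \equiv \binom{r_p}i \bmod p$ for all $i<D$. Thus $\abs{P(n)-P(r_p)}_v \leq \abs{p}_vX_v$ by \eqref{eqn:newton}. Conditions (ii) and (iii), together with \eqref{eqn:P-values}, give $\abs{P(r_p)}_v \leq \abs{p}_vX_v$. Therefore
\[ \abs{P(n)}_v \leq \abs{p}_vX_v. \]

If $v$ is archimedean, then $\abs{\beta_i}_v \leq e^{O(R)}X_v$, since $r+k<R$ in \eqref{eqn:P-values}. We also have $\sum_{i<D}\binom ni \leq (en/D)^D$ and $D \geq R/2$. Hence
\[ \abs{P(n)}_v \leq e^{O(R)}(n/R)^DX_v. \]

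The product formula now gives
\[ 0 \leq h(Q)+R\,h(\xi)+D\log\frac nR+O(R)-\sum_{p \in \cP}\log p. \]
In view of \eqref{eqn:hQ} and the bound $h(\xi) \leq C_1$, this proves Theorem~\ref{hasse}. \qed

\section{Proof of the degree bound and irreducibility} \label{sec:proofs}

\subsection{Proof of Theorem~\ref{degree-bound}: counting primes}

Fix an integer $J_0$ with $\log J_0 \geq 4\mu(C_3+4)$.

\begin{proposition} \label{counting}
For each integer $J \geq J_0$, there exist $\delta_J>0$ and $n_J$ with the following property. Let $n \geq n_J$, and let $\xi \neq 1/\lambda$ be a root of $F_n$ such that
\begin{equation} \label{eqn:sparse}
\sum_{j \in Z(\xi),\ 1 \leq j \leq J}\frac1j \leq \frac{\log J}{4\mu}.
\end{equation}
Then $[\QQ(\xi):\QQ] \geq \delta_Jn$.
\end{proposition}

\begin{proof}
Put $d=[\QQ(\xi):\QQ]$ and $R=\lfloor n/(2J)\rfloor$. For large $n$, we have $R \geq R_0$ and $n/R \leq 3J$. For $1 \leq j \leq J$, let $\cP_j$ be the set of primes $p$ with
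\[ \frac{n-\gamma R}j<p \leq \frac nj. \]
Such a prime satisfies $p>R$ and $n=jp+r_p$ with $0 \leq r_p<\gamma R$. In particular, the sets $\cP_j$ are disjoint. By the prime number theorem,
\[ \sum_{p \in \cP_j}\log p=\frac{\gamma R}j+o(n) \]
as $n \to \infty$ with $J$ fixed.

Let $\cP$ consist of those $p \in \cP_j$, for $j \leq J$ outside $Z(\xi)$, such that $\abs{\xi}_v \leq 1$ and $\abs{F_j(\xi)}_v \geq 1$ for every $v \mid p$. Since $F_n(\xi)=0$, Lemma~\ref{lucas} shows that $\abs{F_{r_p}(\xi)}_v \leq \abs{p}_v$ at all these places. By Theorem~\ref{height-bound}, we have $h(\xi) \leq C_1$. So Theorem~\ref{hasse} applies to $\cP$.

The heights of $\xi,F_1(\xi),\dotsc,F_J(\xi)$ are bounded in terms of $J$. By Lemma~\ref{few-primes}, the primes that we discarded from the sets $\cP_j$ with $j \notin Z(\xi)$ satisfy $\sum\log p \leq C(J)\,d$, for some $C(J)>0$. By \eqref{eqn:sparse}, the sum of $1/j$ over these $j$ is at least $\gamma\log J$. Hence
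\[ \gamma^2R\log J-o(n)-C(J)\,d \leq \sum_{p \in \cP}\log p \leq \Bigl(1-\frac3{4\mu}\Bigr)R\log(3J)+C_3R. \]
Since $\gamma^2 \geq 1-\frac1{2\mu}$, it follows that
\[ C(J)\,d \geq \Bigl(\frac{\log J}{4\mu}-C_3-2\Bigr)R-o(n) \geq 2R-o(n). \]
The error term does not depend on $\xi$. For large $n$, we obtain $d \geq n/(3J\,C(J))$.
\end{proof}

\subsection{Proof of Theorem~\ref{degree-bound}: the remaining roots}

\begin{lemma} \label{density-zero}
If $\xi \in \Qbar$ is not exceptional, then $Z(\xi)$ has density zero.
\end{lemma}

\begin{proof}
Suppose that $Z(\xi)$ has positive upper density. By Szemer\'edi's theorem \cite{Sze75}, applied in intervals of a fixed large length, $Z(\xi)$ contains infinitely many arithmetic progressions of length $\mu$ with bounded common difference. So infinitely many of them have the same common difference $q$.

By Lemma~\ref{contiguity}, for $0 \leq i \leq \mu$ we have $F_{r+iq}(\xi)=\ell_i(r)u_r$, where $\ell_i$ is a row vector over $\Qbar(N)$. These $\mu+1$ rows are linearly dependent. So there are $m \leq \mu$ and polynomials $P_0,\dotsc,P_m$, with $P_m \neq 0$, such that
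\[ \sum_{i=0}^mP_i(r)F_{r+iq}(\xi)=0 \qquad (r \geq 0). \]
Choose one of our progressions which starts beyond all integer roots of $P_m$. The recurrence extends it to an infinite arithmetic progression in $Z(\xi)$. This contradicts Lemma~\ref{no-progression}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{degree-bound}]
Let $\Sigma$ be the finite set of non-exceptional roots of $F_1F_2\dotsm F_{J_0}$, and let $\xi \in \Sigma$. By Lemma~\ref{density-zero} and partial summation, \eqref{eqn:sparse} holds for some $J \geq J_0$ depending on $\xi$. Since the degree of $\xi$ is fixed, Proposition~\ref{counting} shows that $F_n(\xi) \neq 0$ for all large $n$.

Thus, when $n$ is large, a non-exceptional root $\xi$ of $F_n$ lies outside $\Sigma$. For such a root, the sum in \eqref{eqn:sparse} with $J=J_0$ is empty. Proposition~\ref{counting} then gives $[\QQ(\xi):\QQ] \geq \delta_{J_0}n$. The finitely many remaining $n$ are covered by decreasing the constant.
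\end{proof}

\subsection{Proof of Theorem~\ref{main}: a factor of large degree}

\begin{proposition} \label{large-factor}
Let $n=p+r$, where $p$ is prime, $r \geq 0$ and $4r+2<p$. Let $K$ be a number field in which $p$ is unramified. Then $F_n$ has an irreducible factor over $K$ of degree at least $n-3r-1$.
\end{proposition}

\begin{proof}
For $r<k<p$, the coefficient $\binom nk$ is divisible by $p$. Since $a \geq 2$, it follows that
\[ F_n \equiv U+x^pV \pmod{p^2} \]
for some $U,V \in \ZZ[x]$ of degree at most $r$. By Lemma~\ref{lucas}, we have $U \equiv F_r$ and $V \equiv 2^sF_r$ modulo $p$.

Put $x_1=-2^{-s} \in \ZZ_p^\times$, and substitute $x=x_1(1+y)$. Let $f \in \ZZ_p[y]$ be the polynomial obtained from $F_r$. Then $x_1^pV \equiv -f \bmod p$, so $U+x_1^pV=pW$ for some $W \in \ZZ_p[y]$ of degree at most $r$. Define $\ell \in \ZZ[y]$ by $(1+y)^p=1+y^p+p\,\ell$. We obtain
\begin{equation} \label{eqn:mod-p2}
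F_n \equiv p\,(W-f\ell)+x_1^pV\,y^p \pmod{p^2}.
\end{equation}

We claim that $E=W-f\ell$, reduced modulo $p$, vanishes to order at most $2r+1$ at $y=0$. In $\FF_p[y]$ we have $(1+y)\ell'=1-y^{p-1}$, and hence
\[ (1+y)(E'f-Ef') \equiv (1+y)(W'f-Wf')-f^2 \pmod{y^{p-1}}. \]
The right-hand side has degree at most $2r<p-1$. It is non-zero, because its value at $y=-1$ is $-F_r(0)^2=-1$. So the left-hand side vanishes to order at most $2r$ at $y=0$, which proves the claim.

Let $e_i$ be the $p$-adic valuation of the coefficient of $y^i$ in $F_n$. Let $i_0 \leq 2r+1$ be the order of vanishing of $E \bmod p$ at $y=0$, and let $i_1 \geq p$ be that of $y^pf \bmod p$. By \eqref{eqn:mod-p2},
\[ e_i \geq 2 \ \ (i<i_0), \qquad e_{i_0}=1, \qquad e_i \geq 1 \ \ (i<i_1), \qquad e_{i_1}=0. \]
Since $2i_0<i_1$, the segment from $(i_0,1)$ to $(i_1,0)$ is an edge of the Newton polygon. So there is a root $y$ of valuation $1/(i_1-i_0)$. Its degree over any unramified extension of $\QQ_p$ is at least $i_1-i_0 \geq p-2r-1=n-3r-1$. The proposition follows on embedding $K$ in such an extension.
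\end{proof}

\subsection{Proof of Theorem~\ref{main}: conclusion}

Let $p$ be the largest prime not exceeding $n$. By the prime number theorem, $r=n-p$ is $o(n)$. For large $n$, the hypotheses of Proposition~\ref{large-factor} hold. So $F_n=G_nH_n$ in $K[x]$, where $G_n$ is irreducible over $K$, $H_n(0)=1$ and $\deg H_n \leq 3r+1$.

Every root of $H_n$ has degree at most $(3r+1)[K:\QQ]$ over $\QQ$, which is less than $C_2n$ when $n$ is large. By Theorem~\ref{degree-bound}, every root of $H_n$ is exceptional. By Lemma~\ref{exceptional}(ii), $H_n$ is a product of powers of $1+4^cx$ and $1+2^sx$, and in particular $G_n \in \QQ[x]$. This proves Theorem~\ref{main}(ii). If $a$ is even and $s \geq 1$, then $H_n=1$ by Lemma~\ref{exceptional}(iii), which proves Theorem~\ref{main}(i). \qed

\end{document}
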